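\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\hR}{\hat R}
\newcommand{\hL}{\hat L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Global solvability and scattering for the Kirchhoff equation with generic large localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}
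\maketitle

\begin{abstract}
We study the Kirchhoff equation on $\R^n$, $n\ge1$, with data in $H^2\times H^1$ which decay faster than every exponential. We prove that an open and dense set of such data, with no restriction on their size, generates global solutions. These solutions have bounded second order energy and scatter to free waves whose speed is determined by the conserved energy. For compactly supported data we prove that every solution either blows up in finite time or scatters.
\end{abstract}

\section{Introduction}
This paper is concerned with large solutions of the Cauchy problem
\begin{equation}\label{K}
\begin{cases}
\pa_t^2u-\left(1+\|\nabla u(t,\cdot)\|^2\right)\Delta u=0, & t>0,\ x\in\R^n,\\
u(0,x)=u_0(x),\quad \pa_tu(0,x)=u_1(x), & x\in\R^n,
\end{cases}
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. The equation goes back to Kirchhoff's model \cite{K} of a vibrating string. It is locally well posed in $H^2\times H^1$, but the conserved energy does not control this norm. Global solvability has been obtained under two kinds of hypotheses.

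The first kind is smallness together with decay in $x$. A typical consequence of the results of Greenberg-Hu and D'Ancona-Spagnolo is the following.

\begin{Thm}[\cite{DS,GH}]\label{Thm0}
Let $u_0,u_1\in C_0^\infty(\R^n)$. If $|\ve|$ is small enough, then the solution with data $(\ve u_0,\ve u_1)$ is global.
\end{Thm}

The scattering of small solutions was studied in \cite{Gh,Yz,Ma,MR1}; see the survey \cite{MR2}.

The second kind allows large data but restricts their Fourier transforms. It covers analytic data \cite{B,AS}, quasianalytic data \cite{Ni,GG1}, and the classes of Manfrin \cite{M02,M05} and Hirosawa \cite{H06}. Hirosawa \cite{H14} extended the latter classes to the ultradifferentiable scale, and that paper is our starting point. The data in \cite{M02,M05,H06,H14} satisfy
\begin{equation}\label{gap}
\int_{\rho_j\le|\xi|\le2\rho_j}\left(|\xi|^2|\hat u_0|^2+|\hat u_1|^2\right)d\xi\le Ce^{-\delta\rho_j}
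\end{equation}
for some $\delta>0$ and some sequence $\rho_j\to\infty$. Hypotheses of this kind are destroyed by arbitrarily small compactly supported perturbations, and the resulting theorems do not describe the solution as $t\to\infty$.

\begin{Rem}
A nonzero compactly supported datum is not quasianalytic, and it does not satisfy (\ref{gap}) either. Indeed, the spherical mean $g(\la)$ of the integrand is then a nonzero entire function of exponential type, bounded on $\R$. Hence $\int_1^\infty\la^{-2}|\log g|\,d\la<\infty$ (see \cite{Ko}). But (\ref{gap}) and Jensen's inequality give $\int_{\rho_j}^{2\rho_j}\la^{-2}|\log g|\,d\la\ge\delta/8$ for all large $j$.
\end{Rem}

For more general large data, lower bounds for the life span are known \cite{MR3,GG2}. Global solvability for all Sobolev data was announced in the preprint \cite{X}, which we do not use; later work such as \cite{GG2} treats the problem as open. It does hold for Pohozaev's integrable variant of the equation \cite{Po,CKV}. In the opposite direction, Ghisi-Gobbino \cite{GG3} recently gave an example of blow-up for an abstract Kirchhoff equation with a special nonlinearity and an external force.

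Our purpose is to remove the smallness in Theorem \ref{Thm0} for an open and dense set of localized data, and to determine the asymptotic behavior of the solutions.

The mechanism is easiest to see for $n=1$ and real data supported in $[-\rho,\rho]$. Put $a^2=1+\|u_x\|^2$ and $\tau=\int_0^ta\,dt'$. The dilation identity, in the spirit of Morawetz \cite{Mo}, and the finite speed of propagation give
\[
\int_0^\tau\frac{\|u_t\|^2+a^2\|u_x\|^2}{2a}\,d\tau'\le C+(\rho+\tau)\|u_t\|\,\|u_x\|.
\]
On a level set of the energy of (\ref{K}), the \emph{minimum} of the integrand turns out to equal the \emph{maximum} of $\|u_t\|\|u_x\|$. This forces $\|u_x\|$ to converge, whatever the size of the data. We combine this observation with a monotone quantity which limits the transfer of energy to high frequencies.

\section{Preliminaries and main theorems}
\subsection{Strong solutions}
A strong solution on $[0,T)$ is a solution in $\bigcap_{k=0}^2C^k([0,T);H^{2-k})$. We use the standard local theory (see \cite{AG,AP}): each datum in $H^2\times H^1$ has a unique strong solution on a maximal interval $[0,T_*)$, and $\|\Delta u\|+\|\nabla u_t\|$ is unbounded if $T_*<\infty$. With $s(t):=\|\nabla u(t,\cdot)\|^2$, the energy $E$ given by
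\begin{equation}\label{E}
2E=\|u_t\|^2+s+\tfrac12s^2
\end{equation}
is conserved. We define $s_*\ge0$, $c\ge1$ and $\si(t)$ by
\begin{equation}\label{c}
2s_*+\tfrac32s_*^2=2E,\qquad c^2=1+s_*=\frac{1+2\sqrt{1+3E}}{3},\qquad \si=s-s_*.
\end{equation}

\begin{Def}
A global solution $u$ \emph{scatters} if there is a finite energy solution $u_+$ of $\pa_t^2u_+-c^2\Delta u_+=0$, with $c$ as in (\ref{c}), such that
\[
\lim_{t\to\infty}\left(\|\nabla(u-u_+)(t,\cdot)\|+\|\pa_t(u-u_+)(t,\cdot)\|\right)=0.
\]
\end{Def}

\subsection{Classes of localized data}
\begin{Def}
Let $\cX$ be the Fr\'echet space of all pairs $(u_0,u_1)$ for which the norms
\[
\|(u_0,u_1)\|_\ka:=\sum_{|\alpha|\le2}\|e^{\ka|x|}\pa^\alpha u_0\|+\sum_{|\alpha|\le1}\|e^{\ka|x|}\pa^\alpha u_1\|
\]
are finite for every $\ka>0$. Let $\cA$ be the space of all pairs such that $e^{\ve|x|^2}u_j$ and $e^{\ve|\xi|^2}\hat u_j$ belong to $L^2$ for $j=0,1$ and some $\ve>0$. Finally, let
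\[
\cG:=\Big\{(u_0,u_1)\in\cX\;;\;T_*=\infty,\ \ \sup_{t\ge0}\left(\|\Delta u\|+\|\nabla u_t\|\right)<\infty\Big\}.
\]
\end{Def}

The space $\cX$ contains every compactly supported element of $H^2\times H^1$. The next lemma is proved in the Appendix.

\begin{Lemm}\label{dense}
$\cA$ and $C_0^\infty\times C_0^\infty$ are dense subspaces of $\cX$. For each element of $\cA$ there is $D$ such that $\|(u_0,u_1)\|_\ka\le e^{D\ka^2}$ for all $\ka\ge1$.
\end{Lemm}

\begin{Thm}\label{MThm}
For every $n\ge1$ the set $\cG$ is open and dense in $\cX$. More precisely:
\begin{itemize}
\item[(i)] For each element of $\cG$ there are $\ka,\ve>0$ such that all elements of $\cX$ within distance $\ve$ of it in the norm $\|\cdot\|_\ka$ belong to $\cG$.
\item[(ii)] $\cA\subset\cG$.
\item[(iii)] Every solution with data in $\cG$ scatters, and satisfies $\si(t)=O(t^{-1/2})$ and $\si\in L^2(0,\infty)$.
\end{itemize}
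\end{Thm}

The second theorem has no exceptional set.

\begin{Thm}\label{Thm2}
Let $(u_0,u_1)\in H^2\times H^1$ be supported in $\{|x|\le\rho\}$. Then the following statements hold with a constant $C=C(n,E)$.
\begin{itemize}
\item[(i)] $t\,\si(t)^2+\int_0^t\si^2\,dt'\le C(1+\rho)$ for all $t<T_*$.
\item[(ii)] If $T_*=\infty$, then the solution scatters.
\item[(iii)] If $C(1+\rho)^3\left(1+\|\Delta u(t,\cdot)\|^2+\|\nabla u_t(t,\cdot)\|^2\right)<t$ for a single $t<T_*$, then $(u_0,u_1)\in\cG$.
\end{itemize}
\end{Thm}

\begin{Rem}
Cutting off elements of $\cA$ far from the origin, we see that $\cG\cap(C_0^\infty\times C_0^\infty)$ is dense in $\cX$ and in every $H^{k+1}\times H^k$. For each of these data, global solvability and scattering persist under all sufficiently small $H^2\times H^1$ perturbations supported in any given ball.
\end{Rem}

\begin{Rem}
The density of analytic data and the lower semicontinuity of the life span \cite{GG2} show that the data with $T_*=\infty$ form a dense $G_\delta$ set. That argument gives no interior point, no bound uniform in time and no asymptotics. It gives no compactly supported data either, since these form a meager subset of $\cX$.
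\end{Rem}

\section{Estimates of a linearized problem}
In this section $u$ is a strong solution of $\pa_t^2u-a(t)^2\Delta u=0$ with data in $\cX$, where $a\in C^1$ and $1\le a\le a_1$. Constants $C$ depend only on $n$ and $a_1$.

\subsection{Reduction to a first order system on the line}
We use a form of the translation representation of Lax-Phillips \cite{LP}. Let $\mathcal H=L^2(S^{n-1})$, with the counting measure if $n=1$. Its norm is $|\cdot|$, and its inner product $\ip{\cdot}{\cdot}$ is linear in the first variable. The norm and inner product of $L^2(\R;\mathcal H)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. All Fourier transforms are unitary.

The functions $\hat u_0,\hat u_1$ are entire. For $\zeta=\la+i\ka$ with $\ka\ge0$, let $v(t,\zeta)\in\mathcal H$ solve
\[
v_{tt}+a^2\zeta^2v=0,\qquad \pa_t^jv(0,\zeta)(\om)=2^{-1/2}\zeta^{\frac{n-1}2}\hat u_j(\zeta\om)\quad(j=0,1),
\]
where $0\le\arg\zeta\le\pi$. On the real axis $v=2^{-1/2}\la^{(n-1)/2}\hat u(t,\la\om)$. For $b>0$ we put
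\[
\hR^b=b^{-1/2}(v_t-ib\zeta v),\qquad \hL^b=b^{-1/2}(v_t+ib\zeta v).
\]
Their restrictions to the real axis are the Fourier transforms of $\mathcal H$-valued functions $R^b,L^b$ of $y\in\R$. We omit the superscript when $b=a(t)$. The density $|R^b|^2-|L^b|^2$ does not depend on $b$, and for real $\la$ we have
\begin{equation}\label{LR}
\ip{\hL^b}{\hR^b}=b^{-1}\left(|v_t|^2-b^2\la^2|v|^2\right)+2i\la\Re\ip{v}{v_t}.
\end{equation}

We take $\tau=\int_0^ta\,dt'$ as the time variable, so that $t\le\tau\le a_1t$, and we put
\[
q=\frac{\pa_\tau a}{2a},\qquad Q(\tau)=\int_0^\tau q^2\,d\tau',\qquad \Gamma(\tau)=\int_0^\tau|q|\,d\tau'.
\]
A direct computation gives
\begin{equation}\label{sys}
\pa_\tau\hR=-i\zeta\hR-q\hL,\qquad \pa_\tau\hL=i\zeta\hL-q\hR,
\end{equation}
that is, $(\pa_\tau+\pa_y)R=-qL$ and $(\pa_\tau-\pa_y)L=-qR$.

Let $(Jf)(\om)=f(-\om)$ and $\gamma(\la)=\exp(-\frac{i\pi}2(n-1)\operatorname{sgn}\la)$, and define $U$ by
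\[
\widehat{UF}(\la)=\gamma(\la)J\hat F(-\la).
\]
Then $U$ is unitary, $U^2=1$ and $U\pa_y=-\pa_yU$. Since $v(t,\la)=\gamma(\la)Jv(t,-\la)$, we have $L^b=UR^b$. The parallelogram law now gives
\begin{equation}\label{norms}
\|R^b\|^2=\frac{\|u_t\|^2+b^2\|\nabla u\|^2}{b},\qquad
\|\pa_yR^b\|^2=\frac{\|\nabla u_t\|^2+b^2\|\Delta u\|^2}{b}.
\end{equation}
For $k=0,1$ and $N\ge0$ we define
\[
A_k(\tau)=\|\pa_y^kR\|^2,\quad W_k(\tau)=\int|y-\tau|\,|\pa_y^kR|^2dy,\quad H_N(\tau)=\int_{|\la|\ge N}|\hR|^2d\la.
\]
From (\ref{sys}) and $|\hL(\la)|=|\hR(-\la)|$ we obtain
\begin{equation}\label{HN}
H_N(\tau)\le e^{2\Gamma(\tau)}H_N(0).
\end{equation}

\subsection{Estimate ahead of the wave front}
For $\ka\ge0$ let
\[
K_\ka=\int_\R(1+|\zeta|^2)\left(|\hR(0,\zeta)|^2+|\hL(0,\zeta)|^2\right)d\la,\qquad\zeta=\la+i\ka.
\]
The following lemma is proved in the Appendix.

\begin{Lemm}\label{data}
We have $K_\ka^{1/2}\le C(1+\ka)^n\|(u_0,u_1)\|_{2n\ka+1}$. If the data are supported in $\{|x|\le\rho\}$, then $K_\ka^{1/2}\le D(1+\ka)^ne^{n\rho\ka}$ with $D$ independent of $\ka$.
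\end{Lemm}

We introduce the nondecreasing function
\begin{equation}\label{B}
B(\tau):=1+\inf_{\ka\ge1}\left(\frac{\log^+K_\ka}{\ka}+\frac{Q(\tau)}{\ka^2}\right).
\end{equation}
It plays the role of the radius of the support of the data.

\begin{Prop}\label{front}
With $B=B(\tau)$ we have
\begin{equation}\label{exp}
\sum_{k=0}^1\int_{y>\tau+B}e^{2(y-\tau-B)}\left(|\pa_y^kR|^2+|\pa_y^kL|^2\right)dy\le1.
\end{equation}
Consequently, for $k=0,1$,
\begin{equation}\label{out}
\int(y-\tau)_+\left(|\pa_y^kR|^2+|\pa_y^kL|^2\right)dy\le2A_kB+1.
\end{equation}
\end{Prop}
\begin{proof}
Let $\ka>0$ and $S=|\hR|^2+|\hL|^2$. By (\ref{sys}),
\[
\pa_\tau S\le2\ka S-4\ka|\hL|^2+4|q||\hR||\hL|\le\left(2\ka+\min\{q^2/\ka,\,2|q|\}\right)S.
\]
Thus $\zeta^k\hR$ and $\zeta^k\hL$ are holomorphic in the upper half plane and continuous on its closure, and their $L^2$ norms on horizontal lines are locally bounded in $\ka\ge0$. By the Paley-Wiener theorem, their restrictions to $\R+i\ka$ are, up to the factor $i^k$, the Fourier transforms of $e^{\ka y}\pa_y^kR$ and $e^{\ka y}\pa_y^kL$. Hence
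\[
\sum_{k=0}^1\int e^{2\ka(y-\tau)}\left(|\pa_y^kR|^2+|\pa_y^kL|^2\right)dy\le K_\ka e^{Q(\tau)/\ka}.
\]
By (\ref{B}) the right side is at most $e^{\ka B}$ for some $\ka\ge1$. This gives (\ref{exp}). Finally, (\ref{out}) follows from $(y-\tau)_+\le B+(y-\tau-B)_+$.
\end{proof}

\subsection{Momentum and virial identities}
Let $P$ be the Fourier projection onto $\{N_1\le|\la|<N_2\}$, where $0\le N_1<N_2\le\infty$. For $k\in\{0,1\}$ we put $F=P\pa_y^kR$ and $G=P\pa_y^kL=(-1)^kUF$, and we define
\[
M[F](\tau,y)=\int_y^\infty\left(|F|^2-|G|^2\right)dy'.
\]
Then $|M[F]|\le\|F\|^2$ and
\begin{equation}\label{defect}
\|F\|^2-M[F](\tau,y)=\int_{-\infty}^y|F|^2dy'+\int_y^\infty|G|^2dy'.
\end{equation}

\begin{Lemm}\label{mom}
For fixed $y$, both $M[F](\tau,y)$ and $M[F](\tau,\tau+y)$ are nondecreasing in $\tau$. If $k=0$, then
\begin{equation}\label{flux}
\pa_\tau M[F](\tau,y)=|F|^2+|G|^2,\qquad \frac{d}{d\tau}M[F](\tau,\tau+y)=2|G(\tau,\tau+y)|^2.
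\end{equation}
\end{Lemm}
\begin{proof}
Since $q$ does not depend on $y$, the pair $(F,G)$ solves the same system as $(R,L)$. If $N_2<\infty$, it is smooth in $y$ and
\begin{equation}\label{cons}
\pa_\tau\left(|F|^2-|G|^2\right)+\pa_y\left(|F|^2+|G|^2\right)=0,
\end{equation}
because the terms containing $q$ cancel. This gives (\ref{flux}) and the monotonicity. For $N_2=\infty$ we pass to the limit, using that $R$ and $L$ are continuous in $\tau$ with values in $H^1(\R;\mathcal H)$.
\end{proof}

\begin{Lemm}\label{vir}
Let $k\in\{0,1\}$. The integrals
\[
V_k(\tau):=\int y\,|\pa_y^kR^b|^2dy=-\int y\,|\pa_y^kL^b|^2dy
\]
converge absolutely, are equal, and do not depend on $b$. Moreover,
\[
V_k(\tau)=V_k(0)+\int_0^\tau A_k\,d\tau'.
\]
\end{Lemm}
\begin{proof}
Let $F$ be $\pa_y^kR^b$ or $\pa_y^kL^b$ at a fixed time. The fundamental matrix of (\ref{sys}) and its derivative in $\la$ are bounded for $\la\in\R$. Hence $\hat F$ is continuous, it is $C^1$ for $\la\ne0$, and $\hat F'\in L^2(|\la|>1)$. Near the origin $\hat F'=O(|\la|^{-1/2})$. Thus $\hat F\in L^2\cap L^\infty$ and $\hat F'\in L^{3/2}+L^2$.

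The Hausdorff-Young inequality gives $yF\in L^3+L^2$, so $\int|y||F|^2dy<\infty$ by H\"older's inequality. Letting $h\to0$ in
\[
\int\frac{\sin hy}{h}|F|^2dy=\Re\int\Big\langle i\,\frac{\hat F(\la+h)-\hat F(\la)}{h},\hat F(\la)\Big\rangle d\la,
\]
we get $\int y|F|^2dy=\Re\int\ip{i\hat F'}{\hat F}d\la$. The last integral changes sign when $F$ is replaced by $UF$, which proves the equality.

Therefore $2V_k=\int y(|\pa_y^kR^b|^2-|\pa_y^kL^b|^2)dy$, and this integrand does not depend on $b$. To get the last formula, multiply (\ref{cons}) by $\max\{-Y,\min\{y,Y\}\}$ and integrate. Then let $P$ tend to the identity and $Y\to\infty$.
\end{proof}

\subsection{Consequences of localization near the wave front}
\begin{Lemm}\label{loc}
Let $\theta=9/10$ and $F=P\pa_y^kR$ as above. Uniformly in $P$ and $\tau>0$,
\begin{gather}
\int|y-\tau|^\theta|F|^2dy\le CA_k^{1-\theta}W_k^\theta,\label{loc1}\\
M[F](\tau,0)\ge\|F\|^2-CA_k^{1-\theta}(W_k/\tau)^\theta.\label{loc2}
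\end{gather}
\end{Lemm}
\begin{proof}
The Hilbert transform is bounded on $L^2(|y|^\theta dy)$ for $|\theta|<1$ \cite{St}, and so also for $\mathcal H$-valued functions. The functions $F(y)$ and $JG(-y)$ are obtained from $\pa_y^kR$ by Fourier multipliers which are step functions, bounded by $1$, with at most five jumps. Such multipliers are linear combinations of the identity and modulated Hilbert transforms, and they commute with translations. Hence
\[
\int|y-\tau|^\theta|F|^2dy+\int|y+\tau|^\theta|G|^2dy\le C\int|y-\tau|^\theta|\pa_y^kR|^2dy.
\]
H\"older's inequality and (\ref{defect}) give the result.
\end{proof}

\begin{Lemm}\label{osc}
Let $\phi$ be a continuous odd function on $\R$ of at most linear growth. Let $\tau>0$ and $h=\pi/(2\tau)$. Then
\begin{align*}
\left|\int\phi\,\ip{\hL}{\hR}\,d\la\right|\le{}&2(W_0/\tau)^{1/2}\|\phi\hR\|\\
&+\int\left|(\gamma\phi)(\la+h)-(\gamma\phi)(\la)\right||\hR(-\la)||\hR(\la+h)|\,d\la.
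\end{align*}
\end{Lemm}
\begin{proof}
Let $f=e^{i\la\tau}\hR$, which is the Fourier transform of $z\mapsto R(\tau,\tau+z)$, and let $g(\la)=Jf(-\la)$. With $\Psi=\gamma\phi\ip{g}{f}$, the integral on the left equals
\[
\int e^{2i\la\tau}\Psi\,d\la=-\frac12\int e^{2i\la\tau}(\Psi_h-\Psi)\,d\la,
\]
where the subscript $h$ means evaluation at $\la+h$. We have
\[
\Psi_h-\Psi=(\gamma\phi)_h\ip{g_h-g}{f_h}+\left((\gamma\phi)_h-\gamma\phi\right)\ip{g}{f_h}+\gamma\phi\ip{g}{f_h-f}.
\]
Since $|e^{-ihz}-1|^2\le2h|z|$, we have $\|g_h-g\|^2=\|f_h-f\|^2\le2hW_0$. Also $\|\phi g\|=\|\phi f\|=\|\phi\hR\|$. The Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\section{Proof of the main theorems}
Let $u$ be the maximal strong solution of (\ref{K}) with data in $\cX$. We apply Section 3 with $a=\sqrt{1+s}$, so that
\[
q=\frac{s_t}{4a^3}.
\]
From now on, constants $C$ depend only on $n$ and an upper bound for $E$. Constants $D$ may depend on the solution, but not on time. By (\ref{E}) and (\ref{norms}) we have $a+A_0\le C$.

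\subsection{Energy conservation and relaxation of the speed}
Put $A_*=2cs_*$. From (\ref{E}), (\ref{c}) and (\ref{norms}) we find
\begin{equation}\label{Ac}
\|R^c\|^2=\frac{2E-\frac12s^2+s_*s}{c}=A_*-\frac{\si^2}{2c}.
\end{equation}
On the other hand $A_0=(2E+\frac12s^2)/\sqrt{1+s}$. This function of $s$ takes the value $A_*$ at $s_*$, and its derivative is $a^{-3}\si\left(1+\frac34(s+s_*)\right)$. Hence
\begin{equation}\label{A0}
C^{-1}\si^2\le A_0-A_*\le C\si^2.
\end{equation}
The opposite signs in (\ref{Ac}) and (\ref{A0}) give our basic estimate.

\begin{Prop}\label{basic}
Throughout the life span,
\[
\tau\si^2+\int_0^\tau\si^2d\tau'+W_0(\tau)\le CB(\tau).
\]
\end{Prop}
\begin{proof}
Lemma \ref{vir} with $b=c$ and (\ref{Ac}) yield the identity
\[
\int(\tau-y)|R^c|^2dy+\frac{\tau\si^2}{2c}+\int_0^\tau(A_0-A_*)\,d\tau'=-V_0(0).
\]
We have $|R^c|\le C(|R|+|L|)$, so the first integral is at least $-CB$ by (\ref{out}). Also $-V_0(0)=\int y|L(0,y)|^2dy\le CB(0)$. By (\ref{A0}) this bounds the first two terms in the proposition. Using Lemma \ref{vir} with $b=a$, and $A_0\ge A_*$, we then get
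\[
W_0=2\int(y-\tau)_+|R|^2dy+\tau A_0-V_0\le CB+\tau(A_0-A_*)\le CB.\qedhere
\]
\end{proof}

The next lemma says that once $B/\tau$ has been small, little energy can ever again move to high frequencies.

\begin{Lemm}\label{tail}
For $N>0$ and $0<\tau_1\le\tau$,
\[
H_N(\tau)\le H_N(\tau_1)+C\left(B(\tau_1)/\tau_1\right)^{9/10}.
\]
In particular, if $T_*=\infty$ and $B(\tau)=o(\tau)$, then $\Omega(N):=\sup_{\tau\ge0}H_N(\tau)\to0$ as $N\to\infty$.
\end{Lemm}
\begin{proof}
Put $\delta=(B(\tau_1)/\tau_1)^{9/10}$. Since $|R|^2-|L|^2=|R^c|^2-|L^c|^2$, we have $M[R]\le\|R^c\|^2$. Lemma \ref{mom}, (\ref{loc2}) and Proposition \ref{basic} give
\[
A_*-\frac{\si(\tau)^2}{2c}\ge M[R](\tau,0)\ge M[R](\tau_1,0)\ge A_*-C\delta.
\]
By (\ref{A0}) it follows that $A_0(\tau)\le A_0(\tau_1)+C\delta$. With $P$ the projection onto $|\la|<N$, the same results give
\[
A_0(\tau)-H_N(\tau)\ge M[PR](\tau,0)\ge M[PR](\tau_1,0)\ge A_0(\tau_1)-H_N(\tau_1)-C\delta.
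\]
This proves the inequality. Together with (\ref{HN}) it gives $\limsup_{N\to\infty}\Omega(N)\le C\delta$ for every $\tau_1$, and the last assertion follows.
\end{proof}

\subsection{Estimate of the second order energy}
We use the analogue for (\ref{K}) of Pohozaev's functional \cite{Po},
\[
I:=1+A_1+\frac{s_t^2}{8a^3}.
\]
By (\ref{LR}) and the equation,
\begin{equation}\label{st}
s_t=\int\la\,\Im\ip{\hL}{\hR}\,d\la=\Re(L,\pa_yR),\qquad s_{tt}=2a\,\Re(\pa_yL,\pa_yR).
\end{equation}
In particular $q^2\le CA_1$ and $1+A_1\le I\le C(1+A_1)$. From (\ref{sys}) and (\ref{st}) we get $dA_1/dt=-qs_{tt}$. Therefore
\begin{equation}\label{I}
\frac{dI}{dt}=-\frac{3s_t^3}{16a^5},\qquad\text{that is,}\qquad\frac{dI}{d\tau}=-12a^3q^3.
\end{equation}
The function $\la\gamma(\la)$ is Lipschitz continuous. Thus Lemma \ref{osc} with $\phi=\la$ gives $|s_t|\le2(A_1W_0/\tau)^{1/2}+C/\tau$. We use this bound and Proposition \ref{basic} for $\tau\ge1$, and the bound $q^2\le CA_1$ for all $\tau$. The result is
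\begin{equation}\label{q}
q^2\le CI\min\{1,B/\tau\}.
\end{equation}

\begin{Lemm}\label{boot}
There is $C_1\ge1$, depending only on $n$ and an upper bound for $E$, with the following property. Let $\La\ge1$ and suppose that $I\le\La^2$ for $0\le\tau\le T$. Let $\ka=C_1\La$ and $b\ge1+\ka^{-1}\log^+K_\ka$. Then, for $0\le\tau\le T$,
\[
B\le2b\max\{1,\tau/b\}^{1/10},\qquad q^2\le C\La^2\min\{1,b/\tau\}^{9/10}.
\]
\end{Lemm}
\begin{proof}
Let $\beta=b+Q/\ka^2$, so that $B\le\beta$. If $C_1$ is large enough, then (\ref{q}) gives $\beta'\le\frac1{10}\min\{1,\beta/\tau\}$. Hence $\beta\le2b$ for $\tau\le b$, and $\tau^{-1/10}\beta$ is nonincreasing. This proves the first bound, and the second follows from (\ref{q}).
\end{proof}

\subsection{Prolongation of nearby solutions}
We prove Theorem \ref{MThm} (i). We need the following standard form of continuous dependence, which is proved in the Appendix.

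\begin{Lemm}\label{cont}
Let $T_0<T_*$. If the data of $\tilde u$ tend to those of $u$ in $H^2\times H^1$, then eventually $\tilde u$ exists for $0\le t\le T_0$, and its functional $\tilde I$ tends to $I$ uniformly there.
\end{Lemm}

Let the data of $u$ be in $\cG$, and fix the constants for energies up to $E+1$. Put $\La^2=\sup I+2$ and $\ka=C_1\La$. By Lemma \ref{data}, a single value of $b$ is admissible in Lemma \ref{boot} for all data close to $(u_0,u_1)$ in the norm $\|\cdot\|_{2n\ka+1}$.

Let $T_0\ge b$. By Lemma \ref{cont}, and since $\tau\ge t$, all sufficiently close data give solutions with $\tilde I\le\La^2-1$ for $\tau\le T_0$. Afterwards, as long as $\tilde I\le\La^2$, Lemma \ref{boot} and (\ref{I}) give
\[
\tilde I\le\La^2-1+C\La^3\int_{T_0}^\infty(b/\tau)^{27/20}d\tau.
\]
If $T_0$ was chosen large enough, the right side is at most $\La^2-\frac12$. By continuity $\tilde I<\La^2$ throughout the life span. Hence $\tilde u$ is global and its data belong to $\cG$. \qed

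\subsection{Uniform bounds for data in $\cA$}
We prove Theorem \ref{MThm} (ii). Let the data be in $\cA$. By Lemmas \ref{dense} and \ref{data} we have $\log^+K_\ka\le D\ka^2$ for $\ka\ge1$. The choice $\ka=1+Q^{1/3}$ in (\ref{B}) gives
\begin{equation}\label{BQ}
B\le D(1+Q^{1/3}).
\end{equation}
Moreover $H_N(0)\le De^{-\ve N^2}$ for some $\ve>0$. Thus by (\ref{HN}),
\begin{equation}\label{gauss}
H_N(\tau)\le De^{-\ve N^2/2}\qquad\text{if }N^2\ge4\Gamma(\tau)/\ve.
\end{equation}

\emph{Step 1: polynomial bounds.} Since
\begin{equation}\label{layer}
A_1=\int_0^\infty2NH_N\,dN,
\end{equation}
(\ref{gauss}) gives $A_1\le D(1+\Gamma)$. Hence $\Gamma'=|q|\le D(1+\Gamma)^{1/2}$, and therefore
\begin{equation}\label{poly}
\Gamma+A_1\le D(1+\tau)^2,\qquad Q\le D(1+\tau)^3,\qquad B\le D(1+\tau).
\end{equation}
In particular the solution is global.

\emph{Step 2: $B(\tau)=o(\tau)$.} For $j\ge0$ let $P_j$ be the projection onto $2^j\le|\la|<2^{j+1}$. By (\ref{flux}),
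\[
\sup_y\int_0^T|P_jR(\tau,y)|^2d\tau\le\|P_jR(T)\|^2+\|P_jR(0)\|^2.
\]
We sum over $j$ and let $T\to\infty$. By monotone convergence the numbers
\[
d_j:=\sup_y\int_0^\infty|P_jR(\tau,y)|^2d\tau
\]
are summable, so $d_j\to0$.

Let $T\ge1$ and $Y\ge2$. By (\ref{loc1}), Proposition \ref{basic} and (\ref{poly}), we have $\int_{|y|>YT}|P_jR|^2dy\le DY^{-9/10}$ for $\tau\le T$. Thus
\[
\delta_j:=\sup_{T\ge1}\frac1T\int_0^T\|P_jR\|^2d\tau\le2Yd_j+DY^{-9/10}.
\]
As $Y$ is arbitrary, $\delta_j\to0$.

By (\ref{gauss}) and (\ref{poly}), for $\tau\le T$ the frequencies $|\la|\ge DT$ contribute a bounded amount to $A_1$. So do the frequencies $|\la|<1$. Consequently
\[
Q(T)\le C\int_0^TA_1\,d\tau\le DT+CT\sum_{2^j\le DT}4^j\delta_j=o(T^3).
\]
Now (\ref{BQ}) gives $B(T)=o(T)$, and Lemma \ref{tail} gives $\Omega(N)\to0$.

\emph{Step 3: $I$ is bounded.} Fix $T>0$ and let $\La^2=\max_{\tau\le T}I$. The constants below do not depend on $T$. We can apply Lemma \ref{boot} with $b=D\La$. For $r\ge1$ put $\tau_1=r^3\La$. Then
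\[
\Gamma(\min\{\tau_1,T\})\le D\La^2r^{33/20},\qquad\text{and}\qquad \frac{B(\tau_1)}{\tau_1}\le Dr^{-27/10}\ \text{ if }\tau_1\le T.
\]
Since $33/20<2$, there is $r_0$ independent of $T$ such that (\ref{gauss}) gives $H_{r\La}(\tau)\le De^{-\ve r^2/2}$ for $r\ge r_0$ and $\tau\le\min\{\tau_1,T\}$. For $\tau_1\le\tau\le T$, Lemma \ref{tail} adds at most $Dr^{-243/100}$. As $H_N\le C$ in any case, we conclude that
\[
H_{r\La}(\tau)\le Dr^{-12/5}\qquad\text{for all }r>0\text{ and }\tau\le T.
\]
Inserting this in (\ref{layer}), we obtain
\[
\La^2\le C+C\La^2\int_0^\infty r\min\{\Omega(r\La),Dr^{-12/5}\}\,dr.
\]
By Step 2 and dominated convergence, the integral tends to $0$ as $\La\to\infty$. Hence $\La$ is bounded independently of $T$, and the data belong to $\cG$. By Lemma \ref{dense}, $\cG$ is dense in $\cX$. \qed

\subsection{Boundedness of $B$}
\begin{Prop}\label{Bbdd}
If the data belong to $\cG$, then $B$ is bounded.
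\end{Prop}
\begin{proof}
It suffices to prove
\begin{equation}\label{QB}
Q(T)\le DB(T)\qquad(T\ge1).
\end{equation}
Indeed, (\ref{B}) with a fixed $\ka\ge1$ such that $\ka^2\ge2D$ then bounds $B$.

Let $\tau\ge1$. Lemma \ref{boot} and Proposition \ref{basic} give
\[
B\le D\tau^{1/10},\qquad q^2+\si^2+W_0/\tau\le D\tau^{-9/10}.
\]
By (\ref{I}) there is a constant $A_\infty$ with $|A_1-A_\infty|\le D\tau^{-7/20}$. Hence Lemma \ref{vir} and (\ref{out}) give
\[
W_1=2\int(y-\tau)_+|\pa_yR|^2dy+\tau A_1-\int_0^\tau A_1\,d\tau'-V_1(0)\le D\tau^{13/20}.
\]
It follows from (\ref{loc2}) that, for $Y\ge1$,
\[
M[R](Y,0)\ge A_*-DY^{-4/5},\qquad M[\pa_yR](Y,0)\ge A_\infty-DY^{-3/10}.
\]
We apply Lemma \ref{mom} along the line $y=\tau-Y$. Using $A_0\to A_*$ and (\ref{defect}), we get
\begin{equation}\label{two}
\int_Y^\infty|L(\tau,\tau-Y)|^2d\tau\le DY^{-4/5},\qquad
\sup_{\tau\ge Y}\int_{y<\tau-Y}|\pa_yR|^2dy\le DY^{-3/10}.
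\end{equation}

Next we claim that
\begin{equation}\label{right}
|s_t|\le2\int_0^\infty|L||\pa_yR|\,dy+D\tau^{-5/8}.
\end{equation}
The form $\mathfrak b(F,G)=\Re(UF,\pa_yG)$ is symmetric, because $U$ is self-adjoint and anticommutes with $\pa_y$. Choose a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Put $R_+=\chi(y/\tau)R$ and $R_-=R-R_+$. By (\ref{st}),
\[
s_t=\mathfrak b(R,R)=2\mathfrak b(R,R_+)+\mathfrak b(R_-,R_-)-\mathfrak b(R_+,R_+).
\]
The first term is bounded by $2\int_0^\infty|L||\pa_yR|dy+C/\tau$. The second is bounded by
\[
\|R_-\|\|\pa_yR_-\|\le C(W_0/\tau)^{1/2}(W_1/\tau+\tau^{-2})^{1/2}\le D\tau^{-5/8}.
\]
For the third, note that $\gamma$ is a linear combination of $1$ and $\operatorname{sgn}\la$. So for $y>0$ the function $UR_+(y)$ is a constant multiple of $\int JR_+(y')(y+y')^{-1}dy'$. An integration by parts gives
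\[
|\mathfrak b(R_+,R_+)|\le C\iint_{y,y'>\tau/4}\frac{|R(y)||R(y')|}{(y+y')^2}\,dy\,dy'\le\frac C\tau.
\]
This proves (\ref{right}).

The last term in (\ref{right}) is in $L^2(1,\infty)$. We estimate the integral in $L^2(1,T)$ by means of the fluxes (\ref{flux}), as in the ghost weight method \cite{Al}. For $Y=1,2,4,\dots$, the region $\{y>0,\ Y\le\tau-y<2Y\}$ contributes at most
\[
D\left(Y^{-3/10}\cdot Y\cdot Y^{-4/5}\right)^{1/2}=DY^{-1/20}
\]
by (\ref{two}) and the Cauchy-Schwarz inequality. These numbers are summable. In the remaining region $y>\tau-1$, (\ref{flux}) and (\ref{out}) give
\[
2\int_0^T\!\!\int_{y>\tau-1}|L|^2dy\,d\tau=\int_{-1}^\infty\left(M[R](T,T+z)-M[R](0,z)\right)dz\le CB(T).
\]
As $A_1$ is bounded, this region contributes at most $DB(T)^{1/2}$. This proves (\ref{QB}).
\end{proof}

\subsection{Scattering}
\begin{Prop}\label{scat}
If $T_*=\infty$ and $B$ is bounded, then $u$ scatters.
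\end{Prop}
\begin{proof}
By Proposition \ref{basic} we have $\si\to0$, $\si\in L^2(0,\infty)$ and $W_0\le D$. By Lemma \ref{tail}, $\Omega(N)\to0$. We shall use the system satisfied by the variables with constant speed,
\begin{equation}\label{sysc}
\pa_t\hR^c+ic\zeta\hR^c=\pa_t\hL^c-ic\zeta\hL^c=\frac{i\zeta\si}{2c}\left(\hL^c-\hR^c\right).
\end{equation}

\emph{Step 1: $f(\tau,\la):=e^{i\la\tau}\hR(\tau,\la)$ converges in $L^2$.} We begin with complex frequencies, by an argument of Hartman-Wintner type \cite{HW}. Let
\[
\tilde a=c+\frac{\si}{2c}=a+\frac{(a-c)^2}{2c},\qquad\tilde\tau=\int_0^t\tilde a\,dt'.
\]
Then $\tilde a\ge1$, and $\tilde\tau-\tau$ converges. For $\zeta=\la+i\ka$ with $\ka>0$, put $X=e^{i\zeta\tilde\tau}\hR^c$ and $Y=e^{i\zeta\tilde\tau}\hL^c$. By (\ref{sysc}),
\[
X_t=\frac{i\zeta\si}{2c}Y,\qquad Y_t=2i\zeta\tilde aY-\frac{i\zeta\si}{2c}X,
\]
and hence
\[
\pa_t\left(|X|^2+|Y|^2\right)\le-2\ka|Y|^2+\frac{|\zeta|^2\si^2}{2\ka}|X|^2.
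\]
Thus $X$ and $Y$ are bounded, locally uniformly in $\zeta$, and $Y\in L^2(0,\infty)$. So $X_t$ is integrable and $X$ converges. Since $a\to c$, we have $\hR=(1+o(1))\hR^c+o(1)\hL^c$. Therefore $f(\tau,\cdot+i\ka)$ converges in $L^2(-N,N)$ for all $\ka,N>0$.

Now $f(\tau,\cdot+i\ka)$ is the Fourier transform of $e^{\ka z}R(\tau,\tau+z)$. For $\ka\le1$ we have $(e^{\ka z}-1)^2\le\ka|z|$ if $z<0$, and $(e^{\ka z}-1)^2\le\ka^2e^{2z}$ if $z>0$. So the bound for $W_0$ and (\ref{exp}) give $\|f(\tau,\cdot+i\ka)-f(\tau,\cdot)\|^2\le D\ka$. Hence
\[
\limsup_{\tau,\tau'\to\infty}\|f(\tau,\cdot)-f(\tau',\cdot)\|\le2\Omega(N)^{1/2}+D\ka^{1/2}.
\]
We let $N\to\infty$ and $\ka\to0$.

\emph{Step 2: $Z(t):=\Re\int u\,\overline{u_t}\,dx$ converges.} By (\ref{LR}),
\[
Z=\int\frac{\Im\ip{\hL}{\hR}}{2\la}\,d\la,\qquad \Im\ip{\hL}{\hR}=\Im\ip{\hL^c}{\hR^c}.
\]
Let $t\ge1$ and $\mu=t^{-3/5}$. Let $\psi\in C_0^\infty(-2,2)$ be real, even and equal to $1$ on $[-1,1]$. We split the integral with the cutoff $\psi(\la/\mu)$.

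For the outer part we use Lemma \ref{osc} with $\phi=(1-\psi(\la/\mu))/(2\la)$. We have $\|\phi\|_{L^4}\le C\mu^{-3/4}$ and $\|(\gamma\phi)'\|_{L^2}\le C\mu^{-3/2}$. Moreover,
\[
\|\hR\|_{L^4}\le C\|R\|_{L^{4/3}}\le C(A_0+W_0)^{1/2}\le D.
\]
So the outer part is $O(t^{-1/2}\mu^{-3/4}+t^{-1}\mu^{-3/2})=O(t^{-1/20})$.

For $|\la|\le2\mu$ we apply Gronwall's inequality to (\ref{sysc}), using $\int_0^t|\si|\,dt'\le Dt^{1/2}$. By (\ref{LR}) we have $\ip{\hL^c}{\hR^c}=m_0+O(|\la|)$ at $t=0$, where $m_0=|v_t(0,0)|^2/c$. Thus
\[
\ip{\hL^c}{\hR^c}=m_0e^{2ic\la t}+O(|\la|t^{1/2}).
\]
The inner part is therefore
\[
m_0\int\psi(\la/\mu)\frac{\sin2c\la t}{2\la}\,d\la+O(t^{-1/10}).
\]
It tends to $\pi m_0/2$, because $\mu t\to\infty$.

\emph{Step 3: conclusion.} By (\ref{K}), (\ref{E}) and (\ref{c}),
\[
Z'=\|u_t\|^2-(1+s)s=-(2+3s_*)\si-\tfrac32\si^2.
\]
Step 2 shows that $\int_0^t\si\,dt'$ converges. Since $a-c=\si/(2c)+O(\si^2)$, so does $\tau-ct$. As $\|R-R^c\|\to0$, Step 1 now shows that $e^{ic\la t}\hR^c$ converges in $L^2(\R;\mathcal H)$. On the half lines $\pm\la>0$ this says that
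\[
e^{\pm ic|\xi|t}\left(\hat u_t\mp ic|\xi|\hat u\right)
\]
converges in $L^2(\R^n)$. For a free wave of speed $c$ these two expressions are constant in time. We take for $u_+$ the free wave for which they equal the two limits.
\end{proof}

Theorem \ref{MThm} (iii) follows from Propositions \ref{basic}, \ref{Bbdd} and \ref{scat}.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Letting $\ka\to\infty$ in (\ref{B}) and using Lemma \ref{data}, we get $B\le1+2n\rho$. So (i) follows from Proposition \ref{basic}, and (ii) from Proposition \ref{scat}. By (\ref{I}) and (\ref{q}),
\[
\left|\frac{d}{d\tau}I^{-1/2}\right|\le C(1+\rho)^{3/2}\tau^{-3/2}.
\]
If the data are not in $\cG$, then $I^{-1/2}\to0$ along a sequence of times approaching the end of the life span. Integrating, we get $\tau\le C(1+\rho)^3I(\tau)$ at all times. This proves (iii).
\end{proof}

\subsection{Concluding remarks}
\begin{itemize}
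\item The proofs apply to a coefficient $a^2=m(s)$ with $m\in C^2([0,\infty))$, $m>0$ and $m'>0$. One defines $s_*$ by $\int_0^{s_*}m+s_*m(s_*)=2E$ and puts $c^2=m(s_*)$. Then
\[
A_*-\|R^c\|^2=\frac1c\int_{s_*}^s\left(m(r)-m(s_*)\right)dr,\qquad
\frac{dA_0}{ds}=\frac{m'(s)\left(a^2s-\|u_t\|^2\right)}{2a^3},
\]
which have the signs needed in (\ref{Ac}) and (\ref{A0}). The functional $I$ becomes $1+A_1+m'(s)s_t^2/(8a^3)$.
\item We do not claim that $\cG=\cX$. Theorem \ref{MThm} shows that the data in $\cX$ leading to blow-up, or to unbounded growth of the second order energy, form a closed nowhere dense set.
\item The rate $\ka$ in Theorem \ref{MThm} (i) depends on the solution. Our argument does not decide whether an open dense set of global solutions also exists in spaces with polynomial weights.
\end{itemize}

\section{Appendix}
\subsection{Proof of Lemma \ref{dense}}
Let $f\in H^4$ and $e^{\ve|x|^2}f\in L^2$. On the unit cube $\Box_\nu$ centered at $\nu\in{\mathbb Z}^n$, interpolation gives
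\[
\|f\|_{H^2(\Box_\nu)}^2\le C\|f\|_{L^2(\Box_\nu)}\|f\|_{H^4(\Box_\nu)}\le De^{-\ve|\nu|^2/2}.
\]
We multiply by $e^{2\ka(|\nu|+\sqrt n)}$ and sum over $\nu$. This gives $\cA\subset\cX$ and the stated bound.

The density of $C_0^\infty\times C_0^\infty$ follows by cutting off and mollifying. If $u_0,u_1\in C_0^\infty$, then $(e^{\delta\Delta}u_0,e^{\delta\Delta}u_1)\in\cA$ for $\delta>0$. This pair converges to $(u_0,u_1)$ in each norm $\|\cdot\|_\ka$ as $\delta\to0$, because the heat kernel is an approximate identity in $L^1(e^{\ka|x|}dx)$. \qed

\subsection{Proof of Lemma \ref{data}}
Let $f$ range over the derivatives of $u_0$ and $u_1$ appearing in $\|\cdot\|_\ka$. For $k=0,1$, the functions $\zeta^k\hR(0,\zeta)$ and $\zeta^k\hL(0,\zeta)$ are linear combinations of the functions $\zeta^{(n-1)/2}\hat f(\zeta\om)$, with bounded coefficients depending on $\om$. Expanding $e^{\ka\om\cdot x}$ in a power series, we get
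\[
|\hat f(\zeta\om)|\le\sum_\alpha\frac{\ka^{|\alpha|}}{\alpha!}\,|\widehat{x^\alpha f}(\la\om)|.
\]
For any $g$, treating $|\la|\ge1$ and $|\la|\le1$ separately, we have
\[
\int_\R\int_{S^{n-1}}(1+|\la|)^{n-1}|\hat g(\la\om)|^2d\om\,d\la\le C\left(\|g\|^2+\|g\|_{L^1}^2\right)\le C\|(1+|x|)^ng\|^2.
\]
Since $|\zeta|\le(1+\ka)(1+|\la|)$ and $\sum_{|\alpha|=l}1/\alpha!=n^l/l!$, Minkowski's inequality gives
\[
K_\ka^{1/2}\le C(1+\ka)^n\sum_f\sum_{l\ge0}\frac{(n\ka)^l}{l!}\left\|(1+|x|)^n|x|^lf\right\|.
\]
The first assertion follows from $(n\ka|x|)^l/l!\le2^{-l}e^{2n\ka|x|}$, and the second from $|x|\le\rho$. \qed

\subsection{Proof of Lemma \ref{cont}}
Let $\ve$ be the distance between the data, and let $\La^2=\max_{t\le T_0}I+1$. Consider an interval $[0,T]\subset[0,T_0]$ on which $\tilde u$ exists and $\tilde I\le\La^2$. The difference $w=\tilde u-u$ satisfies
\[
w_{tt}-(1+s)\Delta w=(\tilde s-s)\Delta\tilde u,\qquad|\tilde s-s|\le C\|\nabla w\|.
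\]
The energy inequality gives $\|w_t\|+\|\nabla w\|\le D\ve$, where $D$ depends only on $u$ and $T_0$. Hence
\[
\tilde s_t-s_t=2\Re\int\left(\nabla w\cdot\overline{\nabla u_t}-\Delta\tilde u\,\overline{w_t}\right)dx=O(\ve),
\]
and (\ref{I}) gives $|\tilde I-I|\le D\ve$ on $[0,T]$. For small $\ve$, continuity and the local theory show that we may take $T=T_0$. \qed

\end{document}
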